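\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\T}{{\bf T}}
\newcommand{\dis}{{\bf d}}
\newcommand{\Dis}{{\bf D}}
\newcommand{\Orb}{{\mathcal O}}
\newcommand{\Par}{{\mathcal P}}
\newcommand{\Lip}{{\mathcal L}}
\newcommand{\MC}{{\mathcal M}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Realization of abelian actions on surfaces]{Every free ergodic $\Z^d$ action can be realized by homeomorphisms of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be $\Z^d$, or any other countably infinite subgroup of the circle. We prove that every free ergodic action of $\Gamma$ is isomorphic to a minimal and uniquely ergodic action by area preserving homeomorphisms of the two-torus. We also determine the countable abelian groups whose free ergodic actions can all be realized by area and orientation preserving homeomorphisms of the disc. In contrast, the Bernoulli shift of ${\bf F}_2\times\Z$ with base $[0,1]$ cannot be realized on any compact orientable surface.
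\end{abstract}

\maketitle

\section{Introduction}

Let a countable group $\Gamma$ act on a standard probability space $(X,\mu)$ by measure preserving maps. The action is \emph{free} if almost every point has trivial stabilizer. A \emph{model} of the action on a compact metric space $Y$ is an action $S$ of $\Gamma$ by homeomorphisms of $Y$, with an invariant probability measure $\nu$, such that $(Y,\nu,S)$ is measurably isomorphic to the given action. A model is \emph{strictly ergodic} if it is minimal and uniquely ergodic. The realization problem asks which actions have models, and in particular strictly ergodic models, on a given compact manifold (see \cite[Section 1.3]{bcl-1}). We study this problem for surfaces.

Jewett \cite{je} and Krieger \cite{kr} showed that every free ergodic action of $\Z$ has a strictly ergodic model on the Cantor set. The corresponding result holds for all countable amenable groups, see Weiss \cite{we}. Lind and Thouvenot \cite{l-t} found area preserving models on the two-torus for ergodic transformations of finite entropy, and Chandgotia and Meyerovitch \cite{c-m} removed the assumption on the entropy. These models are far from uniquely ergodic. Building on an example of Rees \cite{re}, B\'eguin, Crovisier and Le Roux \cite{bcl-1}, \cite{bcl-2} constructed strictly ergodic models on the two-torus for the ergodic transformations that have an irrational rotation as a factor. This excludes all weakly mixing systems.

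These results on manifolds concern a single transformation. For $\Z^d$ with $d\ge2$, the universality theorem of \cite{c-m} gives models inside systems with a property of specification type, but there it is applied to manifolds only for $d=1$. We know of no general realization theorem for commuting homeomorphisms of a surface. Our main result solves the problem on the torus for every $d$, with no condition on the entropy or the spectrum.

\begin{theorem}\label{main}
Let $\Gamma$ be a countably infinite abelian group whose finite subgroups are cyclic, for example $\Gamma=\Z^d$. Then every free ergodic action of $\Gamma$ has a strictly ergodic model on the two-torus. The homeomorphisms in this model are isotopic to the identity, and the invariant measure is the Lebesgue measure.
\end{theorem}

For instance, every Bernoulli shift of $\Z^2$ is isomorphic to a minimal action generated by two commuting area preserving homeomorphisms of the torus. These cannot be Lipschitz, because each of them has infinite entropy. On the disc the same construction gives a complete answer for abelian groups.

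\begin{theorem}\label{disc}
Let $\Gamma$ be a countably infinite abelian group. If the finite subgroups of $\Gamma$ are cyclic, then every free ergodic action of $\Gamma$ has orientation preserving models on the closed annulus, on the closed disc and on the sphere, in which the measure is the normalized area. Otherwise no free action of $\Gamma$ has an orientation preserving model on the closed disc.
\end{theorem}

The next theorem shows that some restriction like commutativity is needed, even for torsion free groups. Its first part applies to ${\bf F}_2\times\Z$, where ${\bf F}_2$ is the free group of rank two.

\begin{theorem}\label{obstruction} Let $\Gamma$ be a countable group.
\begin{enumerate}
\item Suppose that $\Gamma$ contains a product $\Lambda\times\Lambda'$, where $\Lambda$ is non-amenable and $\Lambda'$ is infinite. Then the Bernoulli shift on $[0,1]^{\Gamma}$ has no model on a compact connected orientable surface.
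\item Suppose that $\Gamma$ is nilpotent and not abelian. Then no free action of $\Gamma$ has a minimal model on the two-torus by homeomorphisms isotopic to the identity.
\end{enumerate}
\end{theorem}

We do not treat the existence of models on surfaces of higher genus, or on the torus for groups with non-cyclic finite subgroups.

Our models are limits of conjugates of an action by translations, as in the method of Anosov and Katok \cite{a-k}. Commutativity is therefore automatic. The new ingredient is that the induction carries a whole family of conjugating maps, indexed by $X$, whose members differ by moving points along the vertical circles. We write all the finite patterns of this family, side by side, into one homeomorphism. We then build a new family that moves points along the horizontal circles and selects the pattern prescribed by the point of $X$. The two directions alternate. The errors made in passing from one pattern to another are confined to short intervals at the edge of a tower. This is the device that gives convergence in the Denjoy--Rees technique \cite{re}, \cite{bcl-1}. The use of joinings to produce an isomorphism goes back to Burton and Rothstein \cite{b-r}, and we work in the space of approximate orbits as in \cite{c-m}.

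In Section 2 we choose the translations and prepare the towers. In Section 3 we define families of homeomorphisms and state the inductive step, which is proved in Section 4. The three theorems are proved in Section 5.

\section{Translations and towers}

\subsection{Notation}
Set $\T=\R/\Z$ and $M=\T^2$. Points of $M$ are written $z=(x,y)$, and $\Delta=\{x=y\}$ is the diagonal circle. By $m$ we denote the Lebesgue measure on $\T$ or on $M$. All metrics are denoted by $\dis$, and finite products carry the maximum metric. For a compact metric space $Y$, let $\Lip(Y)$ be the compact set of $1$-Lipschitz functions $Y\to[0,1]$. The weak$^*$ topology on probability measures is given by the metric
$$
\Dis(\nu,\nu')=\sup_{f\in\Lip(Y)}\Big|\int f\,d\nu-\int f\,d\nu'\Big|.
$$

Until the end of the proof of Theorem \ref{main}, the group $\Gamma$ is as in that theorem and is written additively. Its divisible hull is a direct sum of countably many copies of $\Q$ and at most one Pr\"ufer group for each prime. So we may regard $\Gamma$ as a subgroup of $\T$. We will use the following standard fact. If $\Gamma$ acts uniquely ergodically on $Y$, if $\Psi\subset C(Y)$ is compact, and if $\epsilon>0$, then there is a finite non-empty set $E_0\subset\Gamma$ such that
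\begin{equation}\label{uniform}
\Big|\frac1{|E_0|}\sum_{e\in E_0}\psi(ep)-\int\psi\Big|<\epsilon\qquad\text{for all } p\in Y,\ \psi\in\Psi .
\end{equation}

Fix a free ergodic action $(g,\omega)\mapsto g\omega$ of $\Gamma$ on $(X,\mu)$. Every free ergodic action of a countable amenable group has a strictly ergodic model \cite[Theorem 2]{we}. In such a model, take a countable invariant algebra of sets with null boundary that contains a base of the topology. The ergodic averages of these sets converge uniformly, so the Stone space of the algebra is again a uniquely ergodic model. We therefore assume that \emph{$X$ is a zero dimensional compact metric space, that $\Gamma$ acts on it by homeomorphisms, and that $\mu$ is the only invariant probability measure.}

\subsection{The translations}

\begin{lemma}\label{characters}
There are injective homomorphisms $\alpha,\beta:\Gamma\to\T$ such that the action $g(\omega,x,y)=(g\omega,x+\alpha(g),y+\beta(g))$ on $X\times M$ is uniquely ergodic.
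\end{lemma}

\begin{proof}
We first show that the injective homomorphisms meet uncountably many cosets of the torsion subgroup of $\operatorname{Hom}(\Gamma,\T)$. Suppose that $g\in\Gamma$ has infinite order. As an abstract group, $\T$ is the sum of $\Q/\Z$ and a rational vector space, and its automorphisms can send $g$ to any element of infinite order. These elements fill uncountably many cosets of $\Q/\Z$, and the claim follows. Suppose instead that $\Gamma$ is a torsion group. Then it is an increasing union of finite cyclic groups, so its automorphism group is infinite and profinite, and hence uncountable. Since $\Gamma/p\Gamma$ is finite for every $p\ge1$, the torsion subgroup of $\operatorname{Hom}(\Gamma,\T)$ is countable. The claim follows again.

Let $\mathcal E\subset\operatorname{Hom}(\Gamma,\T)$ be the countable group of eigenvalues of $(X,\mu)$. By the claim, there is an injective $\alpha$ with $p\alpha\notin\mathcal E$ for all $p\ne0$. Likewise there is an injective $\beta$ with $q\beta\notin\mathcal E+\Z\alpha$ for all $q\neq0$. Then $p\alpha+q\beta\notin\mathcal E$ whenever $(p,q)\ne(0,0)$.

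An invariant probability measure on $X\times M$ projects to $\mu$. With respect to this measure, the conditional expectation $f$ of $\exp(2\pi i(px+qy))$ on $X$ satisfies $f(g\omega)=\exp(2\pi i(p\alpha+q\beta)(g))f(\omega)$. So $f=0$ unless $(p,q)=(0,0)$, and the measure is $\mu\times m$.
\end{proof}

We carry out the construction in two cases at once. In the \emph{torus case}, $\alpha$ and $\beta$ are given by Lemma \ref{characters}. In the \emph{annulus case} we keep this $\alpha$ and set $\beta=\alpha$. In both cases let
$$
R^g(x,y)=(x+\alpha(g),y+\beta(g)).
$$
In both cases the action on $X\times\T$ defined by $\alpha$, and the one defined by $\beta$, are uniquely ergodic. Whenever we write $X\times\T$ we use $\alpha$. The same statements hold for $\beta$.

\subsection{Boxes and towers}
A finitely generated subgroup of $\Gamma$ can be identified with $\Z^r\times\Z/q\Z$. A \emph{box} is a set of the form $\{0,\dots,n-1\}^r\times\Z/q\Z$ in such a subgroup. From now on $E$ denotes a finite subset of $\Gamma$ with $0\in E=-E$.

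\begin{lemma}\label{cutoff}
Let $E$ and $0<\delta<1$ be given, and let $\Psi$ be a compact set of continuous functions $X\times\T\to[0,1]$. There are a box $F$ and functions $a_t:\Gamma\to[0,1]$, depending continuously on $t\in[0,1]$, such that $a_0=0$ and the following hold for every $t$.
\begin{itemize}
\item[(a)] $|a_t(g+e)-a_t(g)|<\delta$ for $g\in\Gamma$ and $e\in E$.
\item[(b)] If $a_t(g)>0$, then $g+E+E\subset F$.
\item[(c)] $a_1(g)=1$ for more than $(1-\delta)|F|$ elements $g$.
\item[(d)] $0<a_t(g)<1$ for fewer than $\delta|F|$ elements $g$.
\item[(e)] $\big|\sum_g a_t(g)\big(\psi(gp)-\int\psi\big)\big|<\delta|F|$ for $\psi\in\Psi$ and $p\in X\times\T$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $[s]=\min\{1,\max\{0,s\}\}$ and fix an integer $L>1/\delta$. Let $F_0$ be a box in the subgroup generated by $E$. Let $\rho(g)\in[0,\infty]$ be the least number of steps in $E$ that lead from $g$ to $\Gamma\setminus F_0$, and set $b(g)=[(\rho(g)-2)/L]$. Choose $F_0$ so that $b=1$ at more than $(1-\delta/2)|F_0|$ points. This holds for all large boxes, and it is automatic if $E$ generates a finite group.

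Since $\Gamma$ is infinite, there is a box $F$ which is a disjoint union of $k>2/\delta$ translates $g_l+F_0$. Set
$$
a_t(g)=\sum_{l=1}^{k}[kt-l+1]\,b(g-g_l).
$$
If the $l$-th term is positive at $g$, then $g+E+E\subset g_l+F_0$, and on this set all other terms vanish. At most one of the coefficients $[kt-l+1]$ differs from $0$ and $1$. Properties (a)--(d) follow.

To obtain (e), take $E_0$ from (\ref{uniform}) with $\epsilon=\delta/2$, and perform the above construction with $E\cup E_0\cup(-E_0)$ and $\delta/2$. Put $\psi_0=\psi-\int\psi$. For $e\in E_0$ we have
$$
\Big|\sum_g a_t(g)\psi_0((g+e)p)-\sum_g a_t(g)\psi_0(gp)\Big|\le\sum_{g\in F}|a_t(g-e)-a_t(g)|<\frac\delta2|F|.
$$
Averaging over $e\in E_0$ and using (\ref{uniform}) gives (e).
\end{proof}

\begin{lemma}\label{towers}
Let $F$ be a box and $\delta>0$.
\begin{enumerate}
\item There is a clopen set $B\subset X$ such that the sets $gB$, $g\in F$, are pairwise disjoint and have total measure greater than $1-\delta$.
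\item There are finitely many non-degenerate closed intervals $I_i\subset\T$, each shorter than $\delta$, such that all the intervals $\alpha(g)+I_i$, $g\in F$, are pairwise disjoint and have total length greater than $1-\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both actions are free. The Rokhlin lemma for free actions of $\Z^r$ \cite{k-w}, applied to the quotient by $\Z/q\Z$, gives a measurable set whose translates by $F$ are disjoint and have total measure greater than $1-\delta/2$. Approximate it by a set $B'$ which is clopen in the first case, and a finite union of intervals in the second. Remove from $B'$ its translates by the non-zero elements of $F-F$. If the approximation is close, this removes arbitrarily little measure. In the second case, finish by subdividing the intervals and shrinking them slightly.
\end{proof}

\section{Families of homeomorphisms}

\subsection{Definitions}
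A homeomorphism of $M$ is \emph{vertical} if it preserves every circle $\{x\}\times\T$, and \emph{horizontal} if it preserves every circle $\T\times\{y\}$.

\begin{definition}
A vertical family $G$ consists of homeomorphisms $G_{\omega,t}=HK_{\omega,t}$ of $M$, for $\omega\in X$ and $t\in[0,1]$, with the following properties.
\begin{enumerate}
\item $H$ is a homeomorphism isotopic to the identity.
\item Each $K_{\omega,t}$ is vertical and depends continuously on $t$, and $K_{\omega,0}=id$.
\item There is a finite clopen partition of $X$ such that $K_{\omega,t}$ depends only on $t$ and on the atom that contains $\omega$.
\end{enumerate}
Horizontal families are defined in the same way. A family is a vertical or a horizontal family.
\end{definition}

To a family $G$ we associate the action $S_G^g=HR^gH^{-1}$ and the set of \emph{approximate orbits}
$$
\Orb(G)=\big\{(G_{g\omega,t}R^gz)_{g\in\Gamma}:\ \omega\in X,\ t\in[0,1],\ z\in M\big\}\subset M^\Gamma .
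$$
This set is compact in the product topology. Taking $t=0$, we see that it contains every orbit $(S_G^gz)_{g\in\Gamma}$.

By $\lambda_G$ we denote the image of $\mu\times m$ under $(\omega,z)\mapsto(\omega,G_{\omega,1}z)$. By $\nu_{G,t}$ we denote its image under $(\omega,z)\mapsto G_{\omega,t}z$. The marginals of $\lambda_G$ are $\mu$ and $\nu_{G,1}$, and the latter has full support.

\begin{definition}
A vertical family $G$ is $\theta$-thin if there is a continuous map $p:X\times\T\to M$ such that
$$
\int\dis\big(G_{\omega,1}(x,y),\,p(\omega,x)\big)\,d(\mu\times m)<\theta .
$$
For a horizontal family we use $p(\omega,y)$ in place of $p(\omega,x)$.
\end{definition}

\subsection{The statement of the inductive step}

\begin{proposition}\label{step}
Let $G$ be a $\theta$-thin family. Let $E$, a finite clopen partition $\Par$ of $X$, and $0<\epsilon<1$ be given. Then there is an $\epsilon$-thin family $G'$ with the following properties.
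\begin{enumerate}
\item If $u\in\Orb(G')$ and $e\in E$, then $\dis(u(e),S_{G'}^eu(0))<\epsilon$.
\item For every $u\in\Orb(G')$ there is $v\in\Orb(G)$ such that $\dis(u(e),v(e))<\epsilon$ for all $e\in E$.
\item $\Dis(\lambda_{G'},\lambda_G)<\epsilon$.
\item There is a continuous $\pi:X\to M$ with $\int\dis(z,\pi(\omega))\,d\lambda_{G'}<\theta+\epsilon$.
\item There are pairwise disjoint open sets $O_P\subset M$, $P\in\Par$, such that $\lambda_{G'}\big(\bigcup_P P\times O_P\big)>1-\epsilon$.
\item $\Dis(\nu_{G',t},\nu_{G,1})<\epsilon$ for every $t\in[0,1]$.
\end{enumerate}
In the annulus case, if every $G_{\omega,t}$ fixes $\Delta$ pointwise, then so does every $G'_{\omega,t}$.
\end{proposition}

\begin{remark}
Properties (1) and (2) will make the actions converge. Properties (3)--(5) will give the isomorphism, and (6) will give unique ergodicity.
\end{remark}

\section{The inductive step}

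In this section we prove Proposition \ref{step}. Exchanging the two coordinates, together with $\alpha$ and $\beta$, we may assume that $G=HK$ is vertical. The family $G'$ will be horizontal.

Set $\gamma=\epsilon/100$. Choose $0<\delta<\gamma$ such that for all $\omega$
\begin{equation}\label{modulus}
\dis(G_{\omega,t}z,G_{\omega,t'}z')<\gamma\qquad\text{whenever } |t-t'|\le\delta \text{ and } \dis(z,z')\le\delta .
\end{equation}
For $t=t'=0$ this is an estimate for $H$. Let $p$ be the map from the definition of thinness. Let $\Psi$ be the compact set that consists of the functions
$$
\psi_f(\omega,x)=\int f\big(\omega,G_{\omega,1}(x,y)\big)\,dy,\qquad f\in\Lip(X\times M),
$$
and the function
$$
\psi_*(\omega,x)=\int\dis\big(G_{\omega,1}(x,y),p(\omega,x)\big)\,dy .
$$
Then $\int\psi_f=\int f\,d\lambda_G$ and $\int\psi_*<\theta$. We regard $\Lip(M)$ as a subset of $\Lip(X\times M)$.

\subsection{Writing the patterns into one homeomorphism}
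Apply Lemma \ref{cutoff} to $E,\delta,\Psi$. This gives a box $F$ and a function $a=a_1$. Let $I_i$ be the intervals given by Lemma \ref{towers} for $F$ and $\delta$. For $g\in F$, a superscript $g$ on a point, an interval or a vector field in $\T$ denotes its translate by $\alpha(g)$. We call the intervals $I_i^g$ the \emph{levels}. A level $I_i^g$ is \emph{active} if $a(g)>0$.

Let $\mathcal Q$ be a finite clopen partition that refines both $\Par$ and the partition in the definition of $G$. Say that $\omega$ and $\omega'$ have the same \emph{pattern} if, for every $g\in F$, the points $g\omega$ and $g\omega'$ lie in the same atom of $\mathcal Q$. Let $Q_1,\dots,Q_k$ be the classes of this relation. They are clopen. Pick $\omega_j\in Q_j$.

Cut each $I_i$ into $k$ closed intervals $I_{ij}$ of equal length. Let $L_{ij}$ be an open interval, of length greater than $(1-\delta)m(I_{ij})$, whose closure lies in the interior of $I_{ij}$. Let $\tau:\T\to[0,1]$ be a continuous function that equals $1$ on every $L_{ij}$ and vanishes at the endpoints of every $I_{ij}$. For $z=(x,y)$ define
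$$
\Phi(z)=K_{g\omega_j,\;a(g)\tau(x-\alpha(g))}(z)\qquad\text{if } x\in I_{ij}^g,\ g\in F,
$$
and $\Phi(z)=z$ if $x$ lies in no level. The map $\Phi$ is continuous and is a bijection of every vertical circle, so it is a homeomorphism. Replacing $a$ by $sa$, $0\le s\le1$, gives an isotopy from the identity to $\Phi$. Set $H'=H\Phi$. We record two facts.
\begin{itemize}
\item[(H1)] If $x$ lies in no active level, then $H'(x,y)=H(x,y)$.
\item[(H2)] If $a(g)=1$ and $(-g)\omega\in Q_j$, then $H'=G_{\omega,1}$ on $L_{ij}^g\times\T$.
\end{itemize}
The second holds because $\omega$ and $g\omega_j$ lie in the same atom of $\mathcal Q$.

\begin{lemma}\label{shadow}
For every $z\in M$ there are $\omega$ and $t$ such that $\dis(H'R^ez,G_{e\omega,t}R^ez)<\gamma$ for all $e\in E$.
\end{lemma}

\begin{proof}
If none of the points $x+\alpha(e)$, $e\in E$, lies in an active level, take $t=0$ and use (H1). Otherwise $x+\alpha(e_0)\in I_{ij}^{g_0}$ for some $e_0\in E$ and some $g_0$ with $a(g_0)>0$. Put $g=g_0-e_0$. Then $g+E\subset F$ by (b), and $x+\alpha(e)\in I_{ij}^{g+e}$ for every $e\in E$. With $\tau_0=\tau(x-\alpha(g))$ we get
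$$
H'R^ez=G_{(g+e)\omega_j,\;a(g+e)\tau_0}R^ez .
$$
Take $\omega=g\omega_j$ and $t=a(g)\tau_0$, and apply (a) and (\ref{modulus}).
\end{proof}

\begin{lemma}\label{average}
We have $\Dis(H'_*m,\nu_{G,1})\le5\delta$.
\end{lemma}

\begin{proof}
Let $f\in\Lip(M)$, and put $\bar f=\int f\,d\nu_{G,1}=\int\psi_f$. Let $L$ be the union of the intervals $L_{ij}^g$ with $a(g)=1$. Then $m(L)>(1-\delta)^3>1-3\delta$. By (H2),
$$
\int_{L\times\T}(f\circ H'-\bar f)\,dm=\sum_{i,j}\int_{L_{ij}}\ \sum_{g:\,a(g)=1}\big(\psi_f(g\omega_j,x+\alpha(g))-\bar f\big)\,dx .
$$
By (d) and (e), the inner sum has absolute value less than $2\delta|F|$. Since $|F|\sum m(L_{ij})\le1$, the whole expression has absolute value at most $2\delta$. The rest of $M$ contributes at most $3\delta$.
\end{proof}

\subsection{Selecting a pattern}
Choose a continuous function $\chi:\T\to[0,1]$ with $\int\chi>1-2\delta$, whose support lies in the union of the interiors of the levels $I_i^g$ with $a(g)=1$. Choose $r>0$ such that the closed $r$-neighbourhood $Z$ of $\supp\chi$ lies in the same union.

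Let $c_{ij}$ be the midpoint of $L_{ij}$. Let $V_{ij}$ be a smooth vector field on $\T$ that vanishes at $c_{ij}$ and outside the interior of $I_i$, and that points strictly towards $c_{ij}$ at all other interior points of $I_i$. Multiplying these fields by a large constant, we may assume the following. If $x\in Z\cap I_i^g$, and $x'$ is its image under the time one map of $V_{ij}^g$, then
\begin{equation}\label{squeeze}
x'\in L_{ij}^g\qquad\text{and}\qquad\dis\big(H'(x',y),H'(c_{ij}^g,y)\big)<\gamma\ \text{ for all } y\in\T .
\end{equation}

Next, let $C_s$ be the flow of the vector field
$$
c\,\sin(\pi x)\sin(\pi(x-y))\sin(\pi y)\,\frac{\partial}{\partial x},\qquad c>0 .
$$
This field is well defined on $M$ and vanishes on $\Delta$. Every point with $y\ne0$ and $x\ne y$ tends to the circle $x=0$ as $s\to\infty$. Take $c$ so large that $C_1$ maps a set of measure greater than $1-\delta$ into the strip $[-r,r]\times\T$. Finally, let $\zeta:\T\to[0,1]$ be continuous, equal to $0$ on $[-\delta,\delta]$ and equal to $1$ outside $[-2\delta,2\delta]$.

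For $\omega\in X$, $w=(w_1,w_2)\in M$ and $s\in[0,1]$ we define three horizontal homeomorphisms. The first is
$$
C_{w,s}(z)=w+C_s(z-w).
$$
The second, $A_{\omega,w,s}$, is the identity if $w_1$ lies in no level. Otherwise there are unique $g\in F$, $i$ and $j$ such that
\begin{equation}\label{address}
w_1\in I_i^g\qquad\text{and}\qquad(-g)\omega\in Q_j .
\end{equation}
In that case $A_{\omega,w,s}$ acts on the circle $\T\times\{y\}$ as the flow of $V_{ij}^g$ at time $s\zeta(y-w_2)$. The third is
$$
N_{\omega,w,s}=A_{\omega,w,s}\,C_{w,s}.
$$
Note that $N_{\omega,w,0}=id$. For $s=1$, the first factor to be applied gathers most of $M$ near the circle $x=w_1$, and the second carries it to the strip that holds the pattern of $\omega$.

\begin{lemma}\label{select}
Suppose that $w_1\in\supp\chi$, and let $g,i,j$ be given by (\ref{address}). Then for all $z=(x,y)$ outside a set of measure less than $5\delta$, the point $z'=N_{\omega,w,1}z$ lies in $L_{ij}^g\times\T$ and satisfies
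$$
\dis\big(H'z',H'(c_{ij}^g,y)\big)<\gamma,\qquad\dis\big(H'z',G_{\omega,1}(w_1,y)\big)<\gamma .
$$
\end{lemma}

\begin{proof}
Outside a set of measure less than $5\delta$, the first coordinate of $C_{w,1}z$ is within $r$ of $w_1$, and $\zeta(y-w_2)=1$. That coordinate then lies in $Z\cap I_i^g$, and (\ref{squeeze}) gives the first two assertions. Since $a(g)=1$, we have $H'z'=G_{\omega,1}z'$ by (H2). The level $I_i^g$ is shorter than $\delta$, so (\ref{modulus}) gives the last assertion.
\end{proof}

The next lemma is the main estimate. It does not use the modulus of continuity of $H'$, over which we have no control.

\begin{lemma}\label{equivariant}
For all $\omega,w,s,z$ and all $e\in E$ we have
$$
\dis\big(H'N_{e\omega,R^ew,s}R^ez,\ H'R^eN_{\omega,w,s}z\big)<2\gamma .
$$
\end{lemma}

\begin{proof}
We have $C_{R^ew,s}R^e=R^eC_{w,s}$. So the two points are $H'A_1z'$ and $H'A_2z'$, where
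$$
z'=R^eC_{w,s}z,\qquad A_1=A_{e\omega,R^ew,s},\qquad A_2=R^eA_{\omega,w,s}R^{-e}.
$$
Suppose first that $w_1\in I_i^g$ with both $g$ and $g+e$ in $F$. Then $w_1+\alpha(e)\in I_i^{g+e}$ and $(-g-e)(e\omega)=(-g)\omega$. So the same $i$ and $j$ are used in $A_1$ and in $A_2$, and $A_1=A_2$.

Suppose now that we are not in this case. We claim that each of $A_1,A_2$ is either the identity, or is supported in a strip $I\times\T$, where $I$ is an interval shorter than $\delta$ that meets no active level.

The map $A_1$ is supported over the level that contains $w_1+\alpha(e)$, if there is one. If this were an active level $I_i^{g'}$, then $g'-e\in F$ by (b), and $w_1\in I_i^{g'-e}$. This is the case that we have excluded. The map $A_2$ is the identity unless $w_1\in I_i^g$ for some $g\in F$. Then $g+e\notin F$, and $A_2$ is supported over $I_i^g+\alpha(e)$. If this interval met an active level $I_{i'}^{g'}$, then $I_i^g$ would meet the level $I_{i'}^{g'-e}$. Levels are disjoint, so $g+e=g'\in F$, which is a contradiction. This proves the claim.

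Such a strip is preserved by the map that is supported in it, and $H'=H$ on the strip by (H1). It follows from (\ref{modulus}) that both $H'A_1z'$ and $H'A_2z'$ are at distance less than $\gamma$ from $H'z'$.
\end{proof}

\subsection{The new family}
The maps $N_{\omega,w,s}$ are built from translates of finitely many smooth flows. Therefore we can choose $0<\delta'<\delta$ such that, for all $\omega,w,z$,
\begin{equation}\label{modulus-2}
\dis(H'N_{\omega,w,s}z,H'N_{\omega,w,s'}z)<\gamma\qquad\text{whenever } |s-s'|\le\delta'.
\end{equation}
Apply Lemma \ref{cutoff} to $E$, $\delta'$ and $\Psi\cup\{\chi\}$, where $\chi$ is regarded as a function on $X\times\T$. This gives a box $F'$ and functions $a'_t$. Let $B\subset X$ be the clopen set given by Lemma \ref{towers} for $F'$ and $\delta'$. For $\omega\in hB$, $h\in F'$, set
$$
w(\omega)=(\alpha(h),\beta(h)),\qquad s_t(\omega)=a'_t(h).
$$
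For all other $\omega$ set $w(\omega)=0$ and $s_t(\omega)=0$. Define
$$
K'_{\omega,t}=N_{\omega,w(\omega),s_t(\omega)},\qquad G'_{\omega,t}=H'K'_{\omega,t}.
$$
The sets $hB$ and $gQ_j$ are clopen and $s_0=0$, so $G'$ is a horizontal family.

Integrate (e) over the points $(b,0)$, $b\in B$, and use $\mu(B)|F'|\le1$. For every $t$ and every $\psi\in\Psi\cup\{\chi\}$ this gives
\begin{equation}\label{weighted}
\Big|\int s_t(\omega)\Big(\psi(\omega,w_1(\omega))-\int\psi\Big)\,d\mu\Big|<\delta .
\end{equation}
By (c) and (d) we have
\begin{equation}\label{fading}
\mu\{s_1\ne1\}<2\delta,\qquad\mu\{0<s_t<1\}<\delta .
\end{equation}
Hence, for the same functions $\psi$,
\begin{equation}\label{equidistributed}
\Big|\int\psi(\omega,w_1(\omega))\,d\mu-\int\psi\Big|<3\delta .
\end{equation}
Taking $\psi=\chi$ we obtain
\begin{equation}\label{good}
\mu\{\omega: w_1(\omega)\notin\supp\chi\}<5\delta .
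\end{equation}

\begin{proof}[Proof of Proposition \ref{step}]
Let $u(g)=G'_{g\omega,t}R^gz$ and $e\in E$. Then $S_{G'}^eu(0)=H'R^eK'_{\omega,t}z$. If $s_t(\omega)=s_t(e\omega)=0$, this point equals $u(e)$. Otherwise (b) shows that $\omega\in hB$ with both $h$ and $h+e$ in $F'$. Then $w(e\omega)=R^ew(\omega)$ and $|s_t(e\omega)-s_t(\omega)|<\delta'$. By (\ref{modulus-2}) and Lemma \ref{equivariant},
$$
\dis\big(u(e),H'R^eK'_{\omega,t}z\big)<3\gamma .
$$
This proves property (1). Applying Lemma \ref{shadow} to the point $K'_{\omega,t}z$, we get property (2) with the bound $4\gamma$.

Let $\Omega$ be the set of pairs $(\omega,z)$ such that $s_1(\omega)=1$, $w_1(\omega)\in\supp\chi$, and the conclusions of Lemma \ref{select} hold for $\omega$, $w(\omega)$ and $z$. By that lemma, (\ref{fading}) and (\ref{good}), we have $(\mu\times m)(\Omega)>1-12\delta$. On $\Omega$ the point $G'_{\omega,1}(x,y)$ is within $\gamma$ of $G_{\omega,1}(w_1(\omega),y)$. So for $f\in\Lip(X\times M)$,
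$$
\Big|\int f\,d\lambda_{G'}-\int\psi_f(\omega,w_1(\omega))\,d\mu\Big|\le\gamma+12\delta .
$$
Together with (\ref{equidistributed}) this gives $\Dis(\lambda_{G'},\lambda_G)\le16\gamma$, which proves property (3). The map $\pi(\omega)=p(\omega,w_1(\omega))$ is continuous, and in the same way
$$
\int\dis(z,\pi(\omega))\,d\lambda_{G'}\le\int\psi_*(\omega,w_1(\omega))\,d\mu+\gamma+12\delta<\theta+16\gamma .
$$
This proves property (4).

For $P\in\Par$, let $O_P$ be the union of the open sets $H'(L_{ij}^g\times\T)$ over all $i$, $j$ and $g\in F$ with $g\omega_j\in P$. These sets are pairwise disjoint. Let $(\omega,z)\in\Omega$, and let $g,i,j$ be given by (\ref{address}) with $w=w(\omega)$. Then $G'_{\omega,1}z\in H'(L_{ij}^g\times\T)$, and $\omega$ lies in the same atom of $\Par$ as $g\omega_j$. This proves property (5).

With the same $g,i,j$, put $p'(\omega,y)=H'(c_{ij}^g,y)$. If $w_1(\omega)$ lies in no level, put $p'(\omega,y)=0$. The map $p'$ is continuous, and $\dis(G'_{\omega,1}(x,y),p'(\omega,y))<\gamma$ on $\Omega$. So $G'$ is $13\gamma$-thin, and hence $\epsilon$-thin.

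To prove property (6), fix $t$ and $f\in\Lip(M)$. Put $\bar f=\int f\,d\nu_{G,1}$ and
$$
\varphi(\omega)=\int f(G'_{\omega,t}z)\,dm(z)-\bar f .
$$
We have to estimate $\int\varphi\,d\mu$. On the set $\{s_t=0\}$ we have $|\varphi|\le5\delta$ by Lemma \ref{average}. The set $\{0<s_t<1\}$ contributes at most $\delta$. On the set $\{s_t=1\}$ we compare $\varphi(\omega)$ with $\psi_f(\omega,w_1(\omega))-\bar f$. By Lemma \ref{select} and (\ref{good}), they differ by at most $\gamma+5\delta$ outside a set of measure less than $5\delta$, and they always differ by at most $1$. By (\ref{weighted}) and (\ref{fading}), the integral of the second function over $\{s_t=1\}$ has absolute value less than $2\delta$. In total, $|\int\varphi\,d\mu|\le\gamma+18\delta<19\gamma$. This proves property (6).

Finally, suppose that $\beta=\alpha$ and that every $G_{\omega,t}$ fixes $\Delta$ pointwise. Then so do $H$, the maps $K_{\omega,t}$, and hence $H'$. Since $w=w(\omega)\in\Delta$, the map $C_{w,s}$ fixes $\Delta$ pointwise. The map $A_{\omega,w,s}$ could move $(x,x)$ only if $x$ lies in the level that contains $w_1=w_2$. In that case $\zeta(x-w_2)=0$, so the point is fixed. Thus every $G'_{\omega,t}$ fixes $\Delta$ pointwise.
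\end{proof}

\section{The proofs of the theorems}

\subsection{The limit action}
Set $\epsilon_n=2^{-n}$. Let $E_1\subset E_2\subset\cdots$ be finite symmetric sets that contain $0$ and exhaust $\Gamma$. Let $\Par_n$ be a finite clopen partition of $X$ whose atoms have diameter less than $\epsilon_n$. Let $W_1,W_2,\dots$ be a base of the topology of $M$ consisting of non-empty sets.

We construct $\epsilon_n$-thin families $G_n$, open sets $U_n\subset M^\Gamma$, and open sets $\mathcal V_n$ of probability measures on $X\times M$. Writing $S_n=S_{G_n}$ and $\lambda_n=\lambda_{G_n}$, we require
$$
\Orb(G_n)\subset U_n\subset\overline{U_n}\subset U_{n-1},\qquad\lambda_n\in\mathcal V_n\subset\overline{\mathcal V_n}\subset\mathcal V_{n-1}\qquad(n\ge1).
$$
Let $G_0$ consist of identity maps. It is $1$-thin, since $M$ has diameter $1/2$. Let $U_0$ and $\mathcal V_0$ be the whole spaces.

Suppose that step $n-1$ is complete. Since $\Orb(G_{n-1})$ is compact, there are $E\supset E_n$ and $\epsilon\le\epsilon_n$ such that $U_{n-1}$ contains every element of $M^\Gamma$ that is $\epsilon$-close on $E$ to an element of $\Orb(G_{n-1})$. We also take $\epsilon$ so small that $\mathcal V_{n-1}$ contains the $\epsilon$-ball about $\lambda_{n-1}$. Apply Proposition \ref{step} to $G_{n-1}$, $E$, $\Par_n$ and $\epsilon$. We obtain a family $G_n$, a map $\pi_n$ and sets $O^n_P$. By properties (2) and (3), $\Orb(G_n)\subset U_{n-1}$ and $\lambda_n\in\mathcal V_{n-1}$.

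Every $u\in\Orb(G_n)$ satisfies
\begin{equation}\label{limit-1}
\dis(u(e),S_n^eu(0))<\epsilon_n\qquad\text{for } e\in E_n .
\end{equation}
The measure $\lambda=\lambda_n$ satisfies
\begin{equation}\label{limit-2}
\begin{gathered}
\int\dis(z,\pi_n(\omega))\,d\lambda<3\epsilon_n,\\
\lambda\Big(\bigcup_{P\in\Par_n}P\times O^n_P\Big)>1-\epsilon_n,\qquad\lambda(X\times W_n)>0 .
\end{gathered}
\end{equation}
In the torus case the action on $X\times M$ is uniquely ergodic. Apply (\ref{uniform}) to the compact set of functions $(\omega,z)\mapsto f((G_n)_{\omega,t}z)$, where $f\in\Lip(M)$ and $t\in[0,1]$. Together with property (6), this gives a finite set $F_n\subset\Gamma$ such that every $u\in\Orb(G_n)$ satisfies
\begin{equation}\label{limit-3}
\Dis\Big(\frac1{|F_n|}\sum_{g\in F_n}\delta_{u(g)},\ \nu_{G_{n-1},1}\Big)<2\epsilon_n ,
\end{equation}
where $\delta_z$ is the unit mass at $z$.

All these conditions are open. So we can choose $U_n$ and $\mathcal V_n$ with the required inclusions, in such a way that (\ref{limit-1}) holds on $U_n$, (\ref{limit-2}) holds on $\mathcal V_n$, and in the torus case (\ref{limit-3}) holds on $U_n$. This completes the induction.

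\begin{proposition}\label{limit}
For every $g\in\Gamma$, the maps $S_n^g$ converge uniformly to a homeomorphism $S^g$ isotopic to the identity. The maps $S^g$ form an action, and every orbit $(S^gz)_{g\in\Gamma}$ lies in every $U_n$. There is an invariant measure $\nu$ of full support such that $(M,\nu,S)$ is a model of the action on $(X,\mu)$.
\end{proposition}

\begin{proof}
For $l\ge n$, every orbit of $S_l$ lies in $\Orb(G_l)\subset U_n$. By (\ref{limit-1}) we get $\dis(S_l^ez,S_n^ez)<\epsilon_n$ for all $z\in M$ and $e\in E_n$. So $S_n^g$ converges uniformly to a continuous map $S^g$. We have $S^0=id$ and $S^gS^h=S^{g+h}$, so each $S^g$ is a homeomorphism. It is homotopic, and therefore isotopic, to the identity. The orbits of $S$ lie in $\overline{U_{n+1}}\subset U_n$.

Let $\lambda$ be the limit of a subsequence of $\lambda_n$. It lies in every $\mathcal V_n$, so it satisfies (\ref{limit-2}) for every $n$. Its first marginal is $\mu$, and its second marginal $\nu$ has full support.

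Let $e\in E_n$. The measure $\mu\times m$ is invariant under $e\times R^e$. So $\lambda_n$ is also its image under the map $(\omega,z)\mapsto(e\omega,(G_n)_{e\omega,1}R^ez)$. By (\ref{limit-1}), this map is within $\epsilon_n$ of the map $(\omega,z)\mapsto(e\omega,S_n^e(G_n)_{\omega,1}z)$. Hence $\Dis((e\times S_n^e)_*\lambda_n,\lambda_n)\le\epsilon_n$. Passing to the limit, we see that $\lambda$ is invariant under $g\times S^g$ for every $g\in\Gamma$.

By (\ref{limit-2}) the sum $\sum_n\dis(z,\pi_n(\omega))$ is $\lambda$-integrable. So $\pi_n(\omega)\to z$ for $\lambda$-almost every $(\omega,z)$. It follows that $\pi=\lim\pi_n$ exists $\mu$-almost everywhere, and that $\lambda$ is carried by the graph of $\pi$. Thus $\pi_*\mu=\nu$, and the invariance of $\lambda$ gives $\pi(g\omega)=S^g\pi(\omega)$ almost everywhere.

By (\ref{limit-2}) and the Borel--Cantelli lemma, there is a Borel set $X_0$ of full measure with the following property. If $\omega\in X_0$, then for all large $n$ we have $\pi(\omega)\in O^n_P$, where $P$ is the atom of $\Par_n$ that contains $\omega$. For fixed $n$ the sets $O^n_P$ are disjoint. So two points of $X_0$ with the same image lie in the same atom of $\Par_n$ for all large $n$, and they coincide. An injective Borel map between standard Borel spaces is a Borel isomorphism onto its image. Hence $\pi$ is an isomorphism of the two actions.
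\end{proof}

The measure $\nu$ has no atoms, because the action is free and $\Gamma$ is infinite. We will use the theorem of Oxtoby and Ulam \cite{o-u} in the following form (see also \cite{a-p}). On a compact connected surface, a probability measure that has no atoms, has full support and vanishes on the boundary is the image of the normalized area under a homeomorphism.

\subsection{The proof of Theorem \ref{main}}
Let $S$ and $\nu$ be given by Proposition \ref{limit} in the torus case, and let $\nu'$ be any $S$-invariant probability measure. Every orbit $u(g)=S^gz$ satisfies (\ref{limit-3}). Integrating over $z$ with respect to $\nu'$ gives $\Dis(\nu',\nu_{G_{n-1},1})\le2\epsilon_n$. The same holds for $\nu$, so $\Dis(\nu',\nu)\le4\epsilon_n$ for every $n$. Thus $S$ is uniquely ergodic.

Since $\Gamma$ is amenable, every non-empty closed invariant set carries an invariant probability measure. It therefore contains $\supp\nu=M$, and $S$ is minimal. Conjugating $S$ by the homeomorphism given by the Oxtoby--Ulam theorem, we may assume that $\nu=m$. \qed

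\subsection{The proof of Theorem \ref{disc}}
Suppose that the finite subgroups of $\Gamma$ are cyclic, and let $S$ and $\nu$ be given by Proposition \ref{limit} in the annulus case. All the maps in the families $G_n$ fix $\Delta$ pointwise, and $R^g$ preserves $\Delta$. Hence $S^g=R^g$ on $\Delta$. The invariant open set $M\setminus\Delta$ has positive measure, so $\nu(\Delta)=0$ by ergodicity.

Each $S^g$ preserves the orientations of $M$ and of $\Delta$, so it preserves each side of $\Delta$. Cutting $M$ along $\Delta$ therefore gives an orientation preserving model on the closed annulus, which preserves both boundary circles. Collapsing one boundary circle to a point gives a model on the disc, and collapsing each of them gives a model on the sphere. In all three cases the Oxtoby--Ulam theorem allows us to replace the measure by the area.

Conversely, a model of a free action is faithful. By the theorem of Ker\'ekj\'art\'o \cite{c-k}, a periodic homeomorphism of the disc that fixes the boundary pointwise is the identity. So a finite group of orientation preserving homeomorphisms of the disc acts faithfully on the boundary circle, preserving its orientation. Such a group is cyclic. \qed

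\subsection{The proof of Theorem \ref{obstruction}}
We begin with the first part. Put $\Gamma_1=\Lambda\times\Lambda'$. We use Popa's cocycle superrigidity theorem \cite{po}. It says that every measurable cocycle for a Bernoulli shift of $\Gamma_1$ with non-atomic base, with values in a countable group, is cohomologous to a homomorphism. We apply it to a cocycle of the kind studied by Gambaudo and Ghys \cite{g-g}.

Suppose that $(\Sigma,\nu,S)$ is a model. If $\Sigma$ has boundary, we extend the action to the double and keep $\nu$ on one half. So we may assume that $\Sigma$ is closed, of genus $k$. Set $n=k+6$. The diagonal action of $\Gamma_1$ on $(\Sigma^n,\nu^n)$ is a Bernoulli shift with non-atomic base, and almost every $z\in\Sigma^n$ has distinct coordinates. This action commutes with the cyclic permutation $\sigma$ of the first three coordinates.

Fix distinct points $p_1,\dots,p_n\in\Sigma$. Let $\MC$ be the countable group of isotopy classes of homeomorphisms of the pair $(\Sigma,\{p_1,\dots,p_n\})$, and let $\MC_0$ be the subgroup that fixes every $p_i$. For $z$ with distinct coordinates choose a homeomorphism $h_z$ with $h_z(p_i)=z_i$. This can be done locally continuously, and so in a Borel way. Then
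$$
c(g\sigma^l,z)=\big[h_{g\sigma^lz}^{-1}\,S^g\,h_z\big]\in\MC
$$
is a cocycle for the action of $\Gamma_1\times\Z/3\Z$. On $\Gamma_1$ it takes values in $\MC_0$. The class $c(\sigma,z)$ permutes $p_1,p_2,p_3$ cyclically and fixes the other marked points.

By Popa's theorem there are a measurable map $b:\Sigma^n\to\MC_0$ and a homomorphism $\rho:\Gamma_1\to\MC_0$ such that $b(gz)^{-1}c(g,z)b(z)=\rho(g)$ almost everywhere. Put $f(z)=b(\sigma z)^{-1}c(\sigma,z)b(z)$. Since $g$ commutes with $\sigma$, we have
$$
f(gz)=\rho(g)f(z)\rho(g)^{-1}.
$$
So the set of pairs $(z,z')$ with $f(z)=f(z')$ is invariant under $\Gamma_1$. It has positive measure because $\MC$ is countable, and then it has full measure because the action is mixing. Hence $f$ is almost everywhere equal to a constant $f_0$, and the cocycle identity gives $f_0^3=1$.

The class $f_0$ has order three, so it preserves orientation, and it fixes $n-3=k+3$ of the marked points. By Nielsen's theorem \cite[Theorem 7.1]{f-m} it is represented by a homeomorphism of order three. By the Riemann--Hurwitz formula, such a homeomorphism has at most $k+2$ fixed points. This contradiction proves the first part.

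For the second part, suppose that $S$ is such a model. It is faithful. By minimality its measure has full support and no atoms, so we may assume that it is $m$. Since $\Gamma$ is nilpotent and not abelian, it has a non-trivial central element $g$ which is a commutator. The mean displacement with respect to $m$ is a homomorphism to $\R^2$ on the group of all lifts of the action to the plane. So $S^g$ has a lift with mean displacement zero. An area preserving homeomorphism of the torus that is isotopic to the identity and has such a lift has a fixed point \cite{fl}. The fixed set of $S^g$ is closed, and it is invariant because $g$ is central. By minimality $S^g=id$, which is a contradiction. \qed

\end{document}
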